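\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[title]{appendix}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\KL}{\mathcal{D}_{\mathrm{KL}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Info}{\mathsf{I}}

\title{Gaussian coupling of the multivariate empirical process:\\ The optimal exponent in mean square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strong approximations place an empirical process and its Gaussian limit on one probability space. For the empirical distribution function of $n$ uniform points in $[0,1]^d$, dyadic quantile couplings achieve the rate $n^{-1/2}$ up to logarithms when $d\le2$. For $d\ge3$, the known upper and lower bounds differ by a power of $n$. This paper determines the optimal rate in mean square, for every $d\ge3$, up to one factor of $\log\log n$: the quadratic Wasserstein distance in $L^2([0,1]^d)$ between the empirical process and the Brownian bridge is $n^{-1/2}(\log n)^{d-3/2+o(1)}$. The coupling is a block triangular transport of Haar coefficients, ordered by the volume of their supports, whose cost we control through Fisher information. The matching exponent in the lower bound reflects the fact that $n$ points carry about $n\log n$ relevant bits.
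\end{abstract}

\noindent\textbf{Keywords:} Strong approximation $\cdot$ empirical process $\cdot$ Wasserstein distance $\cdot$ triangular transport

\section{Introduction}

Strong approximation is a technique for replacing a random sample by a Gaussian process with an explicit error. A limit theorem compares two laws asymptotically, while a \textit{coupling} compares two paths, and therefore controls all Lipschitz statistics at once. The classical example is the uniform empirical process
\[
\alpha_n(x)=\frac1{\sqrt n}\sum_{i=1}^n\bigl(\one\{X_i\le x\}-x_1\cdots x_d\bigr),\qquad x\in Q=[0,1]^d,
\]
where the $X_i$ are independent and uniform on $Q$. Its limit is the \textit{Brownian bridge} $B$, the centered Gaussian process with covariance $\prod_i\min(x_i,y_i)-\prod_ix_iy_i$.

How closely $\alpha_n$ and $B$ can be coupled depends on the dimension. In the supremum norm, \citet{KMT} obtain the error $n^{-1/2}\log n$ for $d=1$, and \citet{Tusnady} obtains $n^{-1/2}(\log n)^2$ for $d=2$. For $d\ge3$, the established strategies lose a power of $n$. Up to logarithms, \textit{dyadic} constructions give $n^{-1/(2d)}$ \citep{Massart,Rio}, and \textit{finite-dimensional} couplings give $n^{-1/6}$ \citep{DMR}. In the other direction, \citet{Beck} proves the lower bound $n^{-1/2}(\log n)^{(d-1)/2}$. We refer to \citet{CMU} for a recent account.

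In this paper, we measure the error in $L^2(Q)$, the norm of the Cram\'er--von Mises statistic. The best mean-square error is the Wasserstein distance
\[
W_2(\alpha_n,B)=\inf\bigl(\E\|\alpha_n-B\|_{L^2(Q)}^2\bigr)^{1/2},
\]
where the infimum runs over all couplings. For this norm one can also truncate to finitely many modes and apply a high-dimensional central limit theorem \citep{Zhai,EMZ}, which gives $n^{-1/4}$ up to logarithms. To our knowledge, the optimal rate has remained open for $d\ge3$. We identify both the power of $n$ and the power of $\log n$.

\begin{theorem}\label{thm:main}
Let $d\ge3$. There are constants $c,C>0$, depending only on $d$, such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item There is a coupling of $\alpha_n$ and $B$ with
\[
\sup_{x\in Q}\E\,|\alpha_n(x)-B(x)|^2\le C^2\,\frac{(\log n)^{2d-3}(\log\log n)^2}{n}.
\]
\item Every coupling satisfies $\|\alpha_n-B\|_{L^2(Q)}\ge 2c\,n^{-1/2}(\log n)^{d-3/2}$ with probability at least $1-n^{-n}$.
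\end{enumerate}
In particular,
\[
c\,(\log n)^{d-3/2}\le\sqrt n\,W_2(\alpha_n,B)\le C\,(\log n)^{d-3/2}\log\log n .
\]
\end{theorem}

The two bounds differ by a factor $\log\log n$, which we have not been able to remove. The lower bound also applies to the supremum norm, where it exceeds Beck's bound for every $d\ge3$.

Most of the work lies in the upper bound. We begin with triangular couplings, Haar coordinates, and score identities in Section~\ref{sec:tools}. Section~\ref{sec:coupling} builds the coupling from three estimates, which are proved in Appendices~\ref{app:raise}--\ref{app:fine}. We prove the lower bound in Section~\ref{sec:lower} and discuss the remaining gap in Section~\ref{sec:discussion}. Table~\ref{tab:notation} collects our notation.

\begin{table}[ht]
\caption{Notation.}\label{tab:notation}
\centering
\begin{tabular}{rl}
$f\lesssim g$ & $f\le Cg$, with $C$ depending only on $d$\\
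$\|U\|$ & $(\E U^2)^{1/2}$ for a real random variable $U$\\
$\Ent$, $\Info$ & Shannon entropy and mutual information\\
$\KL(V\mid U\,\|\,\gamma)$ & expected divergence of the law of $V$ given $U$ from $\gamma$\\
$r,s$ and $\ell$ & shapes and levels of Haar functions\\
$h_a$, $R_a$, $v_a$ & a Haar function, its support, and the volume of the support\\
$m_\ell$ & number of Haar functions of level $\ell$\\
$\lambda$, $L$, $\tau_\ell$ & Poisson intensity, $L=\log_2\lambda$, and $\tau_\ell=\lambda2^{-\ell}$\\
$S$, $Y$, $G$ & Poisson, smoothed, and Gaussian coefficient vectors\\
$Y^\ell$, $Y^{\le\ell}$ & the coordinates of $Y$ of level $\ell$, or of level at most $\ell$
\end{tabular}
\end{table}

\section{Transport, symmetry, and scores}\label{sec:tools}

\subsection{Block triangular couplings}

A triangular transport transforms each block of a vector conditionally on the blocks before it \citep{Rosenblatt,Knothe}. Bounding its cost by conditional relative entropies is the method of \citet{Marton} and \citet{Talagrand}. We use the following form.

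\begin{lemma}\label{lem:tri}
Let $U,V^1,\dots,V^k$ be random vectors, and let $\gamma_j$ be a centered Gaussian law with covariance at most $\bar\sigma_j^2\mathbf I$. There are independent vectors $G^j\sim\gamma_j$, jointly independent of $U$, such that
\[
\E|V^j-G^j|^2\le2\bar\sigma_j^2\,\KL(V^j\mid U,V^{<j}\,\|\,\gamma_j),\qquad j=1,\dots,k.
\]
\end{lemma}

\begin{proof}
Talagrand's inequality states that $W_2(\nu,\gamma_j)^2\le2\bar\sigma_j^2\KL(\nu\|\gamma_j)$ for every law $\nu$. Given $(U,V^{<j})$, take an optimal coupling of the conditional law of $V^j$ with $\gamma_j$. Draw $G^j$ from this coupling given $V^j$, using fresh randomness. The law of $G^j$ given $(U,V^{<j},G^{<j})$ is then $\gamma_j$.
\end{proof}

To bound the divergences, suppose that $(U,V)$ has a smooth positive density $p$, and let $\zeta=-\nabla\log p(U,V)$ be its \textit{score}. If $\gamma$ has independent centered coordinates with variances $\sigma_a^2$, then the logarithmic Sobolev inequality of \citet{Gross}, applied conditionally on $U$, reads
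\begin{equation}\label{eq:lsi}
\KL(V\mid U\,\|\,\gamma)\le\frac12\sum_a\sigma_a^2\,\|\zeta_a-V_a/\sigma_a^2\|^2,
\end{equation}
where $a$ runs over the coordinates of $V$.

\subsection{Haar coordinates}

On $[0,1]$, the Haar function of order $0$ is the constant $1$. Those of order $j\ge1$ equal $1$ on the left half and $-1$ on the right half of a dyadic interval of length $2^{1-j}$, and vanish elsewhere. We write $h_a$ for their $d$-fold tensor products, with $h_0=1$. The \textit{shape} $s\in\mathbb N_0^d$ of $a$ lists the orders of the factors, and its \textit{level} is $|s|=s_1+\dots+s_d$. The supports $R_a$ of a given shape partition $Q$ and have a common volume $v_a=v_s$. There are at most $(\ell+1)^{d-1}$ shapes of level $\ell$, and
\begin{equation}\label{eq:counts}
2^{-|s|}\le v_s\le2^{d-|s|},\qquad m_\ell\le2^\ell(\ell+1)^{d-1}.
\end{equation}

We identify each coordinate with its sequence of binary digits. Let $\Gamma$ be the compact group that acts on each coordinate by an automorphism of the binary tree. It preserves Lebesgue measure and is transitive on points. It acts on the $h_a$ by signed permutations, preserving each shape and acting transitively on it.

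For $a\ne b$, some element of $\Gamma$ negates one of $h_a,h_b$ and fixes the other. Indeed, choose a coordinate in which the factors differ, and exchange the two halves of the support of a factor of maximal order there. The other factor is constant on this interval. Consequently, any random family $(D_a)$ with finite second moments and a $\Gamma$-invariant law satisfies
\begin{equation}\label{eq:sym}
\E D_aD_b=0\ \text{ for }a\ne b,\qquad \E D_a^2\ \text{ depends only on the shape of }a.
\end{equation}

\begin{lemma}\label{lem:cost}
Let $S^{(n)}_a=\sum_{i\le n}h_a(X_i)$. Suppose that the sample is coupled with independent variables $G_a\sim\mathcal N(0,nv_a)$, $a\ne0$. Then $\alpha_n$ and $B$ can be coupled so that
\[
n\sup_x\E|\alpha_n(x)-B(x)|^2\le\sum_{a\ne0}v_a\,\E(S^{(n)}_a-G_a)^2.
\]
\end{lemma}

\begin{proof}
Apply an independent uniform element of $\Gamma$ to the sample, and the corresponding signed permutation to $G$. This preserves both marginals and the right-hand side, and it makes the law of $D=S^{(n)}-G$ invariant. Let $u_a(x)=v_a^{-1}\int_{[0,x]}h_a$, so that $|u_a|\le\one_{R_a}$. The Haar expansion of $\one_{[0,x]}$ gives $\sqrt n\,\alpha_n(x)=\sum_{a\ne0}u_a(x)S^{(n)}_a$ in mean square. It also shows that $\sqrt n\,B(x)=\sum_{a\ne0}u_a(x)G_a$ defines a Brownian bridge. By Equation~\ref{eq:sym}, the mean square of the difference is at most $\sum_{a\ne0}\one_{R_a}(x)\,\E D_a^2=\sum_{a\ne0}v_a\E D_a^2$.
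\end{proof}

We will twice need to count the boxes that contain two nearby points. Let $x,y$ be independent and uniform in a box of shape $r$. Let $g_i\ge1$ be the position of the first digit at which $x_i$ and $y_i$ differ, counted after the digits fixed by the box, and put $g=\sum_ig_i$. The $g_i$ are independent with $\Prob(g_i=k)=2^{-k}$, so $\E e^{g/2}\lesssim1$. Call a shape $s$ \textit{shared} if $x$ and $y$ lie in the same box of shape $s$. A shared shape satisfies $s_i\le r_i+g_i$ for all $i$. Hence, for every integer $j$,
\begin{equation}\label{eq:shared}
\#\{\text{shared shapes of level }|r|-j\}\le(g+|j|+1)^{d-1}.
\end{equation}
The sum of $h_b(x)h_b(y)$ over all $b$ of shape $s$ is $\pm1$ if $s$ is shared, and $0$ otherwise.

\subsection{Scores of smoothed Poisson vectors}

Let $\Pi$ be a Poisson process on $Q$ with intensity $\lambda$, and put $S_a=\sum_{x\in\Pi}h_a(x)-\lambda\int h_a$. A \textit{system} consists of $\lambda$, a finite set of shapes, and a noise variance $t_s>0$ for each of these shapes. It defines the vector
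\[
Y_a=S_a+\xi_a,\qquad \xi_a\sim\mathcal N(0,t_a),
\]
indexed by the Haar functions of these shapes. Here $t_a=t_s$ for $a$ of shape $s$, and the $\xi_a$ are independent of each other and of $\Pi$. The variance of $Y_a$ is $\sigma_a^2=\lambda v_a+t_a$.

Let $p$ be the density of $Y$ and $\zeta=-\nabla\log p(Y)$. Differentiating the Gaussian kernel gives $\zeta_a=\E[\xi_a\mid Y]/t_a$. By Equation~\ref{eq:sym}, the Fisher information matrix is diagonal:
\begin{equation}\label{eq:fisher}
\E\zeta_a\zeta_b=J_a\one\{a=b\},\qquad J_a=J_s\le1/t_s\quad\text{for $a$ of shape $s$}.
\end{equation}
The \textit{$j$-th reduction} of a system divides $\lambda$ and every $t_s$ by $4^j$, and we mark its quantities with a superscript $(j)$. Thus $Y$ is the sum of four independent copies of its first reduction.

Adding a point at $x$ shifts $Y$ by $\phi(x)=(h_b(x))_b$, a vector with one entry $\pm1$ in each shape. The next lemma compares the score with a linear function through the averaged Taylor remainder
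\[
\rho_a=\frac1{v_a}\int h_a(x)\,\frac{p(Y-\phi(x))-p(Y)+\phi(x)\cdot\nabla p(Y)}{p(Y)}\,dx .
\]
Related expansions of the score underlie the Wasserstein bounds of \citet{Bonis}.

\begin{lemma}\label{lem:score}
In every system, $\|\zeta_a-Y_a/\sigma_a^2\|\le\|\rho_a\|$ and $J_a\le(\lambda v_a)^{-1}+\|\rho_a\|^2$.
\end{lemma}

\begin{proof}
Mecke's formula gives $\E[f(Y)\sum_{x\in\Pi}h_a(x)]=\lambda\int h_a(x)\,\E f(Y+\phi(x))\,dx$ for bounded $f$. Using the orthogonality of the Haar functions, we obtain
\[
\E[S_a\mid Y]=\lambda\int h_a(x)\frac{p(Y-\phi(x))-p(Y)}{p(Y)}\,dx=\lambda v_a(\zeta_a+\rho_a).
\]
Adding $\E[\xi_a\mid Y]=t_a\zeta_a$ yields $Y_a=\sigma_a^2\zeta_a+\lambda v_a\rho_a$, which proves the first bound. Integration by parts gives $\E\zeta_aY_a=1$. Hence $\|\zeta_a-Y_a/\sigma_a^2\|^2=J_a-\sigma_a^{-2}$, which proves the second.
\end{proof}

There are two ways to estimate the effect of a shift $\psi$. The first uses only the noise. Write $\langle\psi,\psi'\rangle_t=\sum_b\psi_b\psi'_b/t_b$ and $M(\psi)=\exp(\langle\psi,\xi\rangle_t-\frac12\langle\psi,\psi\rangle_t)$. Then
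\begin{equation}\label{eq:cm}
\frac{p(Y-\psi)}{p(Y)}=\E[M(\psi)\mid Y],\qquad \E M(\psi)M(\psi')=e^{\langle\psi,\psi'\rangle_t}.
\end{equation}
The second also uses the smoothing provided by the Poisson points. It iterates the convolution identity for scores \citep{Stam,Blachman}.

\begin{lemma}\label{lem:taylor}
If $\langle\psi,\psi\rangle_t\le1$ and $k\in\{2,3\}$, then
\[
\biggl\|\frac{p(Y-\psi)-\sum_{i<k}\frac1{i!}(-\psi\cdot\nabla)^ip(Y)}{p(Y)}\biggr\|\le e^2\Bigl(\sum_b\psi_b^2J_b^{(1)}\Bigr)^{k/2}.
\]
\end{lemma}

\begin{proof}
Write $Y=Y_{[1]}+\dots+Y_{[4]}$ with independent copies of the first reduction. Let $q$ be their density and $\zeta_{[i]}$ their scores. In $p=q*q*q*q$, place one derivative on each of the first $k$ factors and the shift on the fourth. For $0\le\theta\le1$, this gives
\begin{equation}\label{eq:conv}
\frac{(-\psi\cdot\nabla)^kp(Y-\theta\psi)}{p(Y)}=\E\biggl[\frac{q(Y_{[4]}-\theta\psi)}{q(Y_{[4]})}\prod_{i=1}^k\psi\cdot\zeta_{[i]}\biggm|Y\biggr].
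\end{equation}
The factors inside the expectation are independent. The ratio has second moment at most $e^4$ by Equation~\ref{eq:cm}. Each other factor has second moment $\sum_b\psi_b^2J^{(1)}_b$ by Equation~\ref{eq:fisher}. Taylor's formula with integral remainder completes the proof.
\end{proof}

\section{Construction of the coupling}\label{sec:coupling}

We first couple the Poisson coefficients with Gaussian ones, assuming throughout that $\lambda$ is large in terms of $d$. Section~\ref{sec:fixed} then passes to a fixed sample size.

\subsection{Levels and noise}

By Lemma~\ref{lem:cost} and Equation~\ref{eq:counts}, a mean-square error $u$ per coefficient on a level $\ell\le L$ costs $O(uL^{d-1})$. We can therefore afford noise of variance about $L^{d-2}$ on only a few levels, and much less on the others. Set $A=13d+18$ and $H=\lceil3A\log_2L\rceil+1$, and define four variances:
\[
t_{\rm f}=8\cdot4^{2A+1}H(L+1)^{d-2},\qquad t_{\rm c}=6\cdot4^d(2d+3)\log L,\qquad t_*=L^{d+3},\qquad T=L^{2d+3}.
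\]
Let $\ell_1<\ell_2<\ell_3$ be the largest levels at which $\tau_\ell=\lambda2^{-\ell}$ is at least $L^{3A}$, $L^A$, and $t_{\rm f}$, respectively. Then $\ell_3\le L$ and $\ell_3-\ell_1\le H$. We call the levels $1\le\ell\le\ell_2$ \textit{coarse} and the levels $\ell_2<\ell\le\ell_3$ \textit{fine}.

For the rest of this section, $Y$ is the system on the levels $0,\dots,\ell_3$ with noise variance
\[
t_*\ \text{ on level }0,\qquad t_{\rm c}\ \text{ on levels }1,\dots,\ell_1,\qquad t_{\rm f}\ \text{ on levels }\ell_1+1,\dots,\ell_3 .
\]
The cost of this noise is
\begin{equation}\label{eq:noise}
\sum_{\ell=1}^{\ell_3}2^{-\ell}\,\E|Y^\ell-S^\ell|^2\lesssim L^dt_{\rm c}+HL^{d-1}t_{\rm f}\lesssim\Delta,\qquad\text{where }\Delta=L^{2d-3}(\log L)^2 .
\end{equation}

\subsection{Coarse levels}

On the coarse levels, each box contains many points. The law of the coefficients is then so flat that a bounded displacement has the same effect on it as a large amount of additional noise (see Appendix~\ref{app:raise} for the proof).

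\begin{proposition}\label{prop:raise}
There is a vector $\widetilde Y$, constructed from $Y^{\le\ell_2}$ and independent randomness, with the following properties. Its law is that of the system on the levels $0,\dots,\ell_2$ with noise variance $t_*$ on level $0$ and $T$ elsewhere. Moreover, $\widetilde Y_0=Y_0$ and $\E|\widetilde Y^\ell-Y^\ell|^2\lesssim m_\ell$ for $1\le\ell\le\ell_2$.
\end{proposition}

With this much noise, Lemmas~\ref{lem:score} and~\ref{lem:taylor} can be applied alternately, each improving the input of the other (see Appendix~\ref{app:coarse}).

\begin{proposition}\label{prop:coarse}
Let $1\le\ell\le\ell_2$. In the system $\widetilde Y^{\le\ell}$, every $a$ of level $\ell$ satisfies $\|\rho_a\|\lesssim1/\tau_\ell$.
\end{proposition}

For a coarse level $\ell$, let $\gamma_\ell$ be the product Gaussian law with variances $\lambda v_a+T\lesssim\tau_\ell$. Equation~\ref{eq:lsi}, Lemma~\ref{lem:score}, and Proposition~\ref{prop:coarse} give $\KL(\widetilde Y^\ell\mid\widetilde Y^{<\ell}\,\|\,\gamma_\ell)\lesssim m_\ell/\tau_\ell$. We apply Lemma~\ref{lem:tri} with $U=Y_0$ and combine it with Proposition~\ref{prop:raise}. This yields independent vectors $G^\ell\sim\gamma_\ell$, jointly independent of $Y_0$, such that
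\begin{equation}\label{eq:coarse}
\E|Y^\ell-G^\ell|^2\lesssim m_\ell,\qquad1\le\ell\le\ell_2 .
\end{equation}
These vectors are constructed from $Y^{\le\ell_2}$ and independent randomness.

\subsection{Fine levels}

On the fine levels, a single point is no longer a small perturbation, because $\langle\phi(x),\phi(x)\rangle_t$ is of order $L$. However, two typical points of a box share few shapes, so their likelihood ratios are nearly uncorrelated. Averaging over the box gives the following estimate (see Appendix~\ref{app:fine}).

\begin{proposition}\label{prop:fine}
Let $\ell_2<\ell\le\ell_3$. In the system $(Y^{\ell_1+1},\dots,Y^\ell)$, every $a$ satisfies $\|\rho_a\|\lesssim(\log L)^d/\tau_\ell$.
\end{proposition}

This system omits the levels up to $\ell_1$. They have so few coordinates that we can afford to pay their entire entropy. Each $S_a$ takes values in a translate of $\mathbb Z$ and has variance at most $\lambda$, so
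\[
\Ent(S^{\le\ell_1})\lesssim2^{\ell_1}L^{d-1}\cdot L\le\lambda L^{d-3A}.
\]
For a fine level $\ell$, let $\gamma_\ell$ be the product Gaussian law with variances $\lambda v_a+t_{\rm f}\lesssim\tau_\ell$. Put $Y'=(Y^{\ell_1+1},\dots,Y^{\ell-1})$. Then
\begin{align*}
\KL(Y^\ell\mid Y^{<\ell}\,\|\,\gamma_\ell)
&=\KL(Y^\ell\mid Y'\,\|\,\gamma_\ell)+\Info(Y^\ell;Y^{\le\ell_1}\mid Y')\\
&\lesssim m_\ell(\log L)^{2d}/\tau_\ell+\lambda L^{d-3A}.
\end{align*}
The first term is bounded by Equation~\ref{eq:lsi}, Lemma~\ref{lem:score}, and Proposition~\ref{prop:fine}. The second is at most $\Ent(S^{\le\ell_1})$, because $Y^{\le\ell_1}$ is $S^{\le\ell_1}$ plus independent noise.

We now apply Lemma~\ref{lem:tri} with $U=Y^{\le\ell_2}$. It yields independent vectors $G^\ell\sim\gamma_\ell$, jointly independent of $Y^{\le\ell_2}$. Since $\tau_\ell<L^A$ on the fine levels, they satisfy
\begin{equation}\label{eq:fine}
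2^{-\ell}\,\E|Y^\ell-G^\ell|^2\lesssim L^{d-1}(\log L)^{2d}+\tau_\ell^2L^{d-3A}\lesssim L^d,\qquad\ell_2<\ell\le\ell_3 .
\end{equation}

\subsection{Joint coupling of all levels}

We run the coarse and fine constructions with independent auxiliary randomness. The fine Gaussian vectors are independent of all the inputs of the coarse construction. Hence $Y_0,G^1,\dots,G^{\ell_3}$ are mutually independent.

Next, rescale each $G_a$ to have variance $\lambda v_a$. The mean-square change is at most $T^2/\tau_\ell\le1$ on the coarse levels and at most $t_{\rm f}$ on the fine levels. On the levels above $\ell_3$, draw $G_a\sim\mathcal N(0,\lambda v_a)$ independently of everything else. The cost of these last levels is of order
\[
\sum_{\ell>\ell_3}(\ell+1)^{d-1}\tau_\ell\lesssim L^{d-1}t_{\rm f}.
\]
Together with Equations~\ref{eq:noise}--\ref{eq:fine}, this gives independent variables $G_a\sim\mathcal N(0,\lambda v_a)$, $a\ne0$, which are jointly independent of $Y_0$ and satisfy
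\begin{equation}\label{eq:poisson}
\sum_{a\ne0}v_a\,\E(S_a-G_a)^2\lesssim\Delta .
\end{equation}

\begin{remark}[Relation to the Hungarian construction]
The construction of \citet{KMT} is also triangular. It couples each Haar coefficient given the coarser ones, using the fact that the conditional law is binomial. In dimension two, the corresponding laws are hypergeometric. For $d\ge3$ we have no such description, and Propositions~\ref{prop:coarse} and~\ref{prop:fine} take its place.
\end{remark}

\subsection{Fixed sample size}\label{sec:fixed}

Take $\lambda=n/2$, and let $N$ be the number of points of $\Pi$, so that $Y_0=N-\lambda+\xi_0$. For almost every $y$, conditioning on $Y_0=y$ leaves the law of $G$ unchanged. Under the same conditioning, the points of $\Pi$ remain independent and uniform given their number. Define
\[
\kappa(y)=\E\Bigl[\,|N-\lambda-y|+\sum_{a\ne0}v_a(S_a-G_a)^2\Bigm|Y_0=y\Bigr].
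\]
Since $\sqrt{t_*}\le L^{2d-3}$ for $d\ge3$, Equation~\ref{eq:poisson} gives $\E\kappa(Y_0)\lesssim\Delta$.

By Stirling's formula and $1\le t_*\le\lambda$, the density of $Y_0$ is at least a constant multiple of $\lambda^{-1/2}$ on $[-\sqrt\lambda,\sqrt\lambda]$. The average of $\kappa(y)+\kappa(-y)$ over this interval is therefore $O(\Delta)$. Fix $y$ such that $\kappa(y)+\kappa(-y)\lesssim\Delta$ and both $y$ and $-y$ avoid the exceptional null set.

Draw $(\Pi,G)$ and $(\Pi',G')$ independently from the conditional laws at $y$ and $-y$. The variables $G_a+G'_a$ are independent with laws $\mathcal N(0,nv_a)$. The union $\Pi\cup\Pi'$ has $N''$ points, where $\E|N''-n|\lesssim\Delta$. List these points in random order and continue the list with fresh uniform points. The result is an i.i.d.\ uniform sequence $X_1,X_2,\dots$ that is independent of $N''$. Hence, for $a\ne0$,
\[
\E(S^{(n)}_a-S_a-S'_a)^2=v_a\,\E|N''-n|.
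\]
Since $\sum_av_a^2=\sum_sv_s\lesssim1$, we conclude that $\sum_{a\ne0}v_a\E(S^{(n)}_a-G_a-G'_a)^2\lesssim\Delta$. Lemma~\ref{lem:cost} now proves the first part of Theorem~\ref{thm:main}.

\section{Lower bound}\label{sec:lower}

We show that a typical Brownian bridge is far from \textit{every} possible realization of $\alpha_n$. The argument compares a count of point sets with a small ball estimate. \citet{Ullrich} uses the same count to bound quadrature errors for the worst measure from below, and obtains the same exponent for that problem in $L^p$.

The covariance operator of the Brownian sheet has eigenvalues $\prod_i(\pi(k_i-\frac12))^{-2}$, indexed by positive integers $k_1,\dots,k_d$. The number of indices with $k_1\cdots k_d\le u$ is of order $u(\log u)^{d-1}$. The covariance of $B$ differs from that of the sheet by an operator of rank one. By interlacing, its $k$-th largest eigenvalue satisfies
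\[
\theta_k\gtrsim k^{-2}(\log k)^{2d-2}.
\]
Fix $f\in L^2(Q)$. If $\|B-f\|_{L^2(Q)}^2\le k\theta_k/100$, then the first $k$ standardized Karhunen--Lo\`eve coefficients of $B$ lie in a fixed ball of radius $\sqrt k/10$. This ball has volume at most $(2\pi e/100)^{k/2}$, and the density of the coefficients is at most $(2\pi)^{-k/2}$. Therefore
\begin{equation}\label{eq:ball}
\Prob\bigl(\|B-f\|_{L^2(Q)}^2\le k\theta_k/100\bigr)\le(e/100)^{k/2}\le e^{-k}.
\end{equation}

Now round each sample point down to the grid of mesh $n^{-2}$. Each indicator changes on a set of measure at most $dn^{-2}$, so $\alpha_n$ changes by at most $\sqrt{d/n}$ in $L^2(Q)$. The rounded process takes at most $n^{2dn}$ values. Apply Equation~\ref{eq:ball} to each of them with $k=\lceil(2d+1)n\log n\rceil$. Under any coupling, with probability at least $1-n^{-n}$,
\[
\sqrt n\,\|\alpha_n-B\|_{L^2(Q)}\ge\tfrac1{10}\sqrt{nk\theta_k}-\sqrt d\gtrsim(\log n)^{d-3/2}.
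\]
This completes the proof of Theorem~\ref{thm:main}.

\section{Discussion}\label{sec:discussion}

The two bounds meet at the same scale. A level whose boxes contain $\tau$ points on average has about $n(\log n)^{d-1}/\tau$ coefficients, while the sample carries about $n\log n$ relevant bits. The sample can therefore follow a Gaussian vector only down to $\tau\approx(\log n)^{d-2}$. The levels beyond this threshold contribute $\tau(\log n)^{d-1}\approx(\log n)^{2d-3}$ to $nW_2^2$. Proposition~\ref{prop:fine} shows that a coupling can nearly reach this threshold. Propositions~\ref{prop:raise} and~\ref{prop:coarse} show that the coarser levels do not raise the exponent.

The remaining factor $\log\log n$ has a single source. We add noise on $H\asymp\log\log n$ levels near the threshold, and its variance must be proportional to $H$ in Appendix~\ref{app:fine}. We expect the lower bound to give the true order, but we have not proved this. Our upper bound also relies on the symmetries of the uniform law, and it does not control the supremum norm of the error.

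\begin{appendices}

\section{Proof of Proposition~\ref{prop:raise}}\label{app:raise}

In this appendix, all vectors are restricted to the levels $0,\dots,\ell_2$. Their dimension is $m\lesssim2^{\ell_2}L^{d-1}\le\lambda L^{d-1-A}$.

\paragraph{Adding one point.}
Let $\eta$ be the $\ell^1$ distance between the laws of $S+\phi(x)$ and $S$. By symmetry, it does not depend on $x$. We bound it by an entropy argument of the kind used for random walks by \citet{KV}.

Let $\Sigma_k=\sum_{i\le k}\phi(X_i)$. The $X_i$ are independent and enter symmetrically, so
\[
k\,\Info(X_1;\Sigma_k)\le\Ent(\Sigma_k)\le m\log(2k+1).
\]
Let $X$ be an additional independent uniform point. Conditioning on the Poisson number $N$ of points gives
\[
\Info(X;S+\phi(X))\le m\,\E\frac{\log(2N+3)}{N+1}=\frac m\lambda\,\E\log(2N+1)\lesssim L^{d-A}.
\]
By Pinsker's inequality, the laws of $S+\phi(x)$ and $S+\phi(X)$ are at distance $O(L^{(d-A)/2})$ on average over $x$. The distance between the laws of $S+\phi(X)$ and $S$ is at most that between the laws of $N+1$ and $N$, which is $\E|N/\lambda-1|\le\lambda^{-1/2}$. Hence
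\begin{equation}\label{eq:eta}
\eta\lesssim L^{(d-A)/2}=T^{-3}.
\end{equation}

\paragraph{A small score.}
Fix $1\le\ell\le\ell_2$. Consider any system on the levels $0,\dots,\ell_2$ whose noise variance is at least $t_{\rm c}$ on level $\ell$ and equals $T$ on all higher levels. We claim that
\begin{equation}\label{eq:smallscore}
\|\zeta_a\|\lesssim1/T\qquad\text{for every $a$ of level }\ell .
\end{equation}
Let $r$ be the shape of $a$, and let $F=\{i:r_i\ge1\}$. For $x\in R_a$ and $E\subset F$, obtain $x^E\in R_a$ by flipping the $r_i$-th digit of $x_i$ for each $i\in E$. Define the mixed difference
\[
\omega=\omega(x)=\sum_{E\subset F}h_a(x^E)\,\phi(x^E).
\]
Suppose that $b$ has shape $s$ with $s_i<r_i$ for some $i$. Flipping the $r_i$-th digit of $x_i$ then fixes $h_b$ and negates $h_a$, so $\omega_b=0$. Thus the only nonzero entry of $\omega$ on the levels up to $\ell$ is $\omega_a=2^{|F|}$. It follows that
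\[
\langle\omega,\omega\rangle_t\le\frac{4^d}{t_{\rm c}}+\frac{4^d(L+1)^d}{T}\le\frac1\beta,\qquad\text{where }\beta=\frac{t_{\rm c}}{2\cdot4^d}=3\log T .
\]
The noise covariance therefore dominates $\beta\,\omega\omega^\top$. We can write $p=\int f(\theta)\,\mu_\theta\,d\theta$, where $f$ is the $\mathcal N(0,\beta)$ density and $\mu_\theta$ is the law of $S+\theta\omega$ plus a fixed independent Gaussian vector.

Since $\omega$ is a signed sum of at most $2^d$ vectors $\phi(x^E)$, the total variation norm of $\mu_{\theta+j}-\mu_\theta$ is at most $2^d|j|\eta$ for every integer $j$. In the identity $\omega\cdot\nabla p=\int f'(\theta)\mu_\theta\,d\theta$, replace $\mu_\theta$ by $\mu_{\theta-j}$, where $j$ is the integer nearest to $\theta$. As $|j|\le2|\theta|$, we obtain
\[
\E|\omega\cdot\zeta|=\int|\omega\cdot\nabla p|\le\int_{-1/2}^{1/2}\Bigl|\sum_{j\in\mathbb Z}f'(\theta+j)\Bigr|\,d\theta+2^{d+1}\eta\int|\theta f'(\theta)|\,d\theta .
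\]
By Poisson summation, the first term is at most $\sum_{k\ne0}2\pi|k|e^{-2\pi^2k^2\beta}\lesssim e^{-\beta}=T^{-3}$. The last integral equals $1$. With Equation~\ref{eq:eta}, this gives $\E|\omega\cdot\zeta|\lesssim T^{-3}$.

If $x$ is uniform on $R_a$, so is each $x^E$. By orthogonality, the average of $\omega(x)$ is $2^{|F|}$ times the $a$-th unit vector. Hence $\E|\zeta_a|\lesssim T^{-3}$. Moreover, $\E\zeta_a^4\le3$, because $\zeta_a=\E[\xi_a\mid Y]/t_a$ and $t_a\ge1$. H\"older's inequality $\|\zeta_a\|\le(\E|\zeta_a|)^{1/3}(\E\zeta_a^4)^{1/6}$ now proves Equation~\ref{eq:smallscore}.

\paragraph{Raising the noise.}
We treat the levels in the order $\ell=\ell_2,\dots,1$. When we reach level $\ell$, the current vector has the law of the system with variance $T$ above $\ell$ and the original variances elsewhere. Let $u_0\in\{t_{\rm c},t_{\rm f}\}$ be the variance on level $\ell$, so that $t_{\rm c}\le u_0\le T$.

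For $u_0\le u\le T$, let $\nu_u$ be the conditional law of block $\ell$ given the other blocks, when this variance is changed to $u$. It solves the heat equation $\partial_u\nu_u=\frac12\nabla^2\nu_u$. This is a continuity equation whose velocity is half the conditional score. The Wasserstein distance along such a curve is bounded by its kinetic energy \citep{BB}:
\[
W_2(\nu_{u_0},\nu_T)^2\le\frac T4\int_{u_0}^T\int|\nabla\log\nu_u|^2\,d\nu_u\,du .
\]
Averaged over the other blocks, the inner integral is the sum of $\|\zeta_a\|^2$ over level $\ell$. This is $O(m_\ell/T^2)$ by Equation~\ref{eq:smallscore}. We replace block $\ell$ using an optimal conditional coupling of $\nu_{u_0}$ and $\nu_T$, and keep the other blocks fixed. The new vector has the required law on the levels from $\ell$ upward, jointly with the untouched lower levels, and the mean-square displacement is $O(m_\ell)$. Each block moves once, and level $0$ never moves. \qed

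\section{Proof of Proposition~\ref{prop:coarse}}\label{app:coarse}

Write $\tau=\tau_\ell$, so that $L^A\le\tau\le\lambda$. The system has $O(L^d)$ shapes, each with $\lambda v_s\ge\tau$.

\paragraph{Fisher information.}
Put $V_j=\sum_sJ_s^{(j)}$ and $K=\lceil\log_2L\rceil+2$. For $j\le K$, Equation~\ref{eq:fisher} gives
\[
V_j\le\sum_s\frac{4^j}{t_s}\lesssim L^2\Bigl(\frac1{t_*}+\frac{L^d}T\Bigr)\lesssim L^{-d-1}.
\]
The same bound shows that Lemma~\ref{lem:taylor} applies to $\psi=\phi(x)$ in each of these reductions. With $k=2$, it gives $\|\rho_a^{(j)}\|\lesssim V_{j+1}$ for all $a$. By Lemma~\ref{lem:score},
\begin{equation}\label{eq:rec}
J^{(j)}_s\le\frac{4^j}{\lambda v_s}+O(V_{j+1}^2).
\end{equation}
Summing over shapes yields $V_j\le C_1L^d(4^j/\tau+V_{j+1}^2)$ for a constant $C_1\ge1$. The numbers $z_j=C_1L^dV_j$ therefore satisfy
\[
z_K\le\tfrac14,\qquad z_j\le\delta+z_{j+1}^2\quad(j<K),\qquad\text{where }\delta=C_1^2L^{2d}4^K/\tau\in[\lambda^{-1},\tfrac14].
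\]
Since $z_j\le2\max(\delta,z_{j+1}^2)$, downward induction gives $z_j\le\max(2\delta,\frac12\,2^{-2^{K-j}})$. For $j\le2$, we have $2^{-2^{K-j}}\le2^{-L}\le\delta$. Combining this with Equation~\ref{eq:rec}, we obtain
\begin{equation}\label{eq:J1}
V_1,V_2\lesssim\frac{L^{d+2}}\tau,\qquad J_s^{(1)}\lesssim\frac{2^{|s|-\ell}}\tau+\frac{L^{2d+4}}{\tau^2}.
\end{equation}

\paragraph{The remainder.}
Let $a$ have level $\ell$. We apply Lemma~\ref{lem:taylor} with $k=3$, and represent the quadratic term by Equation~\ref{eq:conv} with $k=2$ and $\theta=0$. This gives
\[
\|\rho_a\|\lesssim\biggl\|\frac1{v_a}\int h_a(x)\,(\phi(x)\cdot\zeta_{[1]})(\phi(x)\cdot\zeta_{[2]})\,dx\biggr\|+V_1^{3/2}.
\]
The last term is $O(1/\tau)$, because $\tau\ge L^{3d+6}$. The two scores are independent and have diagonal covariance. The square of the first term is therefore at most $\E\,\Phi(x,y)^2$, where $x,y$ are independent and uniform in $R_a$ and
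\[
\Phi(x,y)=\sum_bJ_b^{(1)}h_b(x)h_b(y).
\]
Only shared shapes contribute to $\Phi$. Equations~\ref{eq:shared} and~\ref{eq:J1} give
\[
|\Phi(x,y)|\lesssim\frac1\tau\sum_{j\ge0}2^{-j}(g+j+1)^{d-1}+\frac{L^{3d+4}}{\tau^2}\lesssim\frac{g^{d-1}}\tau .
\]
Since $\E g^{2d-2}\lesssim1$, we conclude that $\|\rho_a\|\lesssim1/\tau$. \qed

\section{Proof of Proposition~\ref{prop:fine}}\label{app:fine}

Write $\tau=\tau_\ell$, so that $t_{\rm f}\le\tau<L^A$. The system has at most $H$ consecutive levels. We work in its $j$-th reduction, for $0\le j\le2A+1$. There the noise variance is $4^{-j}t_{\rm f}\ge8H(L+1)^{d-2}$.

Let $a$ be any index of the system, with shape $r$, and put $w=H+\lceil8A\log L\rceil$. Call a shape $s$ of the system \textit{near} if $\sum_i(s_i-r_i)_+\le w$, and \textit{far} otherwise. A near shape also satisfies $\sum_i(r_i-s_i)_+\le w+H$. Hence there are at most $P=(3w+1)^d\lesssim(\log L)^d$ near shapes.

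Split $\phi(x)=\psi(x)+\chi(x)$ into its near and far parts. Since $d\ge3$, we have $\langle\psi,\psi\rangle_t\le P/L\le1$. The shape $r$ is near, so $\int h_a\chi=0$ by orthogonality. Consequently $\rho_a^{(j)}=\rho'+\rho''$, where
\[
\rho'=\frac1{v_a}\int h_a\,\frac{p(Y-\psi)-p(Y)+\psi\cdot\nabla p(Y)}{p(Y)}\,dx,\qquad
\rho''=\frac1{v_a}\int h_a\,\frac{p(Y-\psi-\chi)-p(Y-\psi)}{p(Y)}\,dx .
\]

\paragraph{Near shapes.}
Put $\bar J_j=\max_sJ_s^{(j)}$. Lemma~\ref{lem:taylor} with $k=2$ gives $\|\rho'\|\lesssim P\bar J_{j+1}$.

\paragraph{Far shapes.}
By Equation~\ref{eq:cm}, $\rho''$ is the conditional expectation, given $Y$, of $v_a^{-1}\int h_aM(\psi)(M(\chi)-1)\,dx$. The near and far noise coordinates are independent. For independent uniform $x,y\in R_a$, we therefore have
\[
\|\rho''\|^2\le\E\Bigl[e^{\langle\psi(x),\psi(y)\rangle_t}\,\bigl|e^{\langle\chi(x),\chi(y)\rangle_t}-1\bigr|\Bigr].
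\]
The first factor is at most $e$. If $g\le w$, no far shape is shared, and the second factor vanishes. If $g>w\ge H$, Equation~\ref{eq:shared} bounds the number of shared shapes on each level of the system by
\[
\min(2g,L+1)^{d-1}\le2g\,(L+1)^{d-2}.
\]
Summing over at most $H$ levels and dividing by the noise variance gives $|\langle\chi(x),\chi(y)\rangle_t|\le g/4$. Hence
\[
\|\rho''\|^2\le e\,\E\bigl[e^{g/4}\one\{g>w\}\bigr]\le e^{1-w/4}\,\E e^{g/2}\lesssim L^{-2A}.
\]

\paragraph{Iteration.}
Since $L^{-A}<1/\tau$, we have shown that
\begin{equation}\label{eq:rhofine}
\|\rho_a^{(j)}\|\lesssim P\bar J_{j+1}+1/\tau\qquad\text{for every }a .
\end{equation}
Lemma~\ref{lem:score} then gives $\bar J_j\lesssim1/\tau+P^2\bar J_{j+1}^2$ for $j\le2A$. By Equation~\ref{eq:fisher}, $\bar J_{j+1}\le1/L$ for these $j$. For large $L$, it follows that
\[
\bar J_j\le O(1/\tau)+L^{-1/2}\bar J_{j+1}.
\]
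Iterating from $j=2A$ down to $j=1$ yields $\bar J_1\lesssim1/\tau+L^{-A}\lesssim1/\tau$. Equation~\ref{eq:rhofine} with $j=0$ now gives $\|\rho_a\|\lesssim P/\tau$. \qed

\end{appendices}

\end{document}
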